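\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Regularity of Koszul algebras]{The regularity of a Koszul algebra is at most its codimension}
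\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Castelnuovo--Mumford regularity of a commutative Koszul algebra, over any field, is at most its codimension. In particular, it is at most the number of defining quadrics, and a Koszul domain whose degree is at least twice its codimension satisfies the Eisenbud--Goto inequality.

The bound comes from a property of every quotient $R$ of a regular local ring $S$ by an ideal of height $c$: a composite of $c+1$ maps which vanish on $\Tor^R(-,\kk)$ vanishes on $\Tor^S(-,\kk)$. We also show that, up to quasi-isomorphism and a field extension, the augmentation ideal of the Koszul complex of $R$ has trivial $(c+1)$-st power. This restricts the products and Massey products in Koszul homology.
\end{abstract}

\maketitle

\section{Introduction}
Let $S=\kk[x_1,\dots,x_n]$ be a standard graded polynomial ring over a field $\kk$, let $\af\subsetneq S$ be a homogeneous ideal of height $c$, and let $R:=S/\af$. For a graded module $N$ over $Q\in\{S,R\}$ we write
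\[
P^Q_N(t,z):=\sum_{i,j}\dim_\kk\Tor^Q_i(N,\kk)_j\,t^iz^j .
\]
The polynomial $P^S_R$ records the homology $H_*(K_R)=\Tor^S_*(R,\kk)$ of the Koszul complex of $R$. The \emph{regularity} $\reg R$ is the largest $j-i$ such that $t^iz^j$ occurs in it, and $\pdim R$ is the largest such $i$. The ring $R$ is \emph{Koszul} if $\Tor^R_i(\kk,\kk)_j=0$ for $j\neq i$.

An inequality of Serre bounds $P^R_\kk$ in terms of $P^S_R$. By a theorem of Golod \cite{Gol}, the defect in this inequality is governed by the product and the higher Massey products on $H_*(K_R)$. Katth\"an \cite{Kat} showed that the higher products are needed even for monomial ideals, and for such ideals he bounded the arity that has to be considered in terms of $\reg R$. Here we pass in the opposite direction: we restrict the multiplicative structure of $K_R$ for arbitrary ideals, and we obtain a bound on the regularity.

Our main result is the following.

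\begin{theorem}\label{thm:main}
If $R=S/\af$ is Koszul, then $\reg R\leq\hgt\af$.
\end{theorem}

To our knowledge, the best earlier bound for arbitrary Koszul algebras is $\reg R\leq\pdim R$. It goes back to Backelin and to Kempf \cite{Kem}, and it was refined by Avramov, Conca and Iyengar \cite{ACI}. It agrees with Theorem~\ref{thm:main} if $R$ is Cohen--Macaulay, but in general $\pdim R$ is not bounded in terms of $c$. If $\af$ has a quadratic Gr\"obner basis, then the theorem follows by degeneration and polarization from the bound of H\`a and Van Tuyl for edge ideals \cite{HVT}. It is not enough to assume that $\af$ is generated by quadrics, since Koh \cite{Koh} constructed such ideals of doubly exponential regularity.

Theorem~\ref{thm:main} bears on two well-known problems. First, let $\af$ be generated by $g$ quadrics. Avramov, Conca and Iyengar asked whether the $i$-th Betti number of a Koszul algebra $R$ is at most $\binom gi$, which would imply $\reg R\leq g$. The answer is known to be positive for $g\leq4$, see \cite{BHI,MM}. Since $c\leq g$, we obtain $\reg R\leq g$ for all $g$. We do not answer the question on Betti numbers, but we show that $\pdim R\leq g^2$ (Proposition~\ref{prop:pdim}).

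Second, let $\kk$ be algebraically closed and let $\af$ be a prime ideal of degree $e$ without linear forms. Eisenbud and Goto \cite{EG} conjectured that $\reg R\leq e-c$. McCullough and Peeva \cite{MP} showed that $\reg R$ is not even bounded by a polynomial in $e$. For Koszul domains we get $\reg R\leq e-1$, and the conjectured inequality whenever $e\geq2c$ (Corollary~\ref{cor:EG}).

Theorem~\ref{thm:main} is a special case of a counterpart to Serre's inequality. We show in Theorem~\ref{thm:serre} that every standard graded algebra satisfies the coefficientwise inequality
\begin{equation}\label{eq:serre}
P^S_R(t,z)\ \leq\ (1+tz)^n\sum_{r=0}^{c}\left(\frac{P^R_\kk(t,z)-1}{t}\right)^{r}.
\end{equation}
The point is that the sum stops at $c$.

This cut-off is a nilpotency statement. If $\af$ is a monomial ideal, then a nonzero product of $r$ classes in $H_{\geq1}(K_R)$ requires $r$ pairwise coprime generators (cf.~\cite[Sections 2 and 5]{Kat}), so that $r\leq c$. For arbitrary ideals, a degree count gives only $r\leq\pdim R$. Bruns \cite{Bru} proved $r\leq c$ for classes of homological degree one, in local rings containing a field. We show that the nilpotency holds for the whole Koszul complex up to homotopy, in every characteristic. Theorem~\ref{thm:tor} expresses this through maps of $\Tor$, and Theorem~\ref{thm:model} through a nilpotent model of $K_R$.

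The proofs combine two familiar ideas. One is the use of big Cohen--Macaulay modules to replace depth by dimension, which is due to Hochster \cite{Hoc} and underlies \cite{Bru} and \cite{ABI}. The other is the filtration argument known as the ghost lemma \cite{Kel,ABIM}. We apply the second to the homology of $R\otimes_S^{\mathbf L}M$, where $M$ is a big Cohen--Macaulay module.

The paper is organized in the following way. Section~\ref{sec:prelim} collects what we need about DG algebras and big Cohen--Macaulay modules. The theorem on maps of $\Tor$ is proved in Section~\ref{sec:tor}, and the regularity bounds are deduced in Section~\ref{sec:reg}. Section~\ref{sec:massey} treats products and Massey products. In Section~\ref{sec:direct} we look at two cases in which the nilpotency can be seen by elementary means. Section~\ref{sec:remarks} contains examples, the bound on the projective dimension, and open questions.

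\section{Preliminaries}\label{sec:prelim}
In Sections~\ref{sec:prelim}, \ref{sec:tor} and \ref{sec:massey}, $(S,\nf,\kk)$ is a regular local ring, $\af\subseteq\nf$ is an ideal of height $c$, and $R:=S/\af$ has maximal ideal $\mf$. The results apply to the graded situation by localizing at $(x_1,\dots,x_n)$, which changes neither $\Tor(-,\kk)$ nor the height of a homogeneous ideal.

Complexes are graded homologically and are bounded below. For a complex $N$ of $R$-modules, $\Tor^R(N,\kk)$ is the total homology of $N\otimes^{\mathbf L}_R\kk$, and similarly over $S$.

\subsection{Resolutions by DG algebras}\label{ssec:dga}
We refer to \cite{Avr} and \cite[\S6]{FHT} for the material of this subsection. Fix a Tate resolution $A\to R$ over $S$. Thus $A$ is a graded-commutative differential graded algebra (DGA) in non-negative degrees, $A_0=S$, every $A_i$ is a free $S$-module, and $A\to R$ is a quasi-isomorphism. There are quasi-isomorphisms of DGAs
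\begin{equation}\label{eq:zigzag}
K_R\longleftarrow A\otimes_SK_S\longrightarrow A\otimes_S\kk .
\end{equation}

A complex $N$ of $R$-modules is a DG $A$-module via $A\to R$. It admits a surjective quasi-isomorphism $P\to N$ from a semi-free DG $A$-module, and every map of complexes of $R$-modules lifts to these resolutions. The functor $P\otimes_A-$ preserves short exact sequences and quasi-isomorphisms.

Such a $P$ computes both kinds of $\Tor$. It is a free resolution of $N$ over $S$. Moreover, $P\to N$ factors through the quasi-isomorphism $P\to P\otimes_AR$, so $P\otimes_AR$ is a free resolution of $N$ over $R$.

\begin{lemma}\label{lem:split}
Let $L$ be an $R$-module and let $Z$ be a free resolution of $\kk$ over $R$. Let $Q\in\{S,R\}$, and let $F$ be a complex of free $Q$-modules. Then there is an isomorphism, natural in $F$,
\[
H\bigl(F\otimes_Q(L\otimes_RZ)\bigr)\cong H(F\otimes_Q\kk)\otimes_\kk\Tor^R(L,\kk).
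\]
\end{lemma}
\begin{proof}
Let $E$ be a free resolution of $L$ over $R$. We have quasi-isomorphisms
\[
L\otimes_RZ\longleftarrow E\otimes_RZ\longrightarrow E\otimes_R\kk .
\]
The last complex consists of $\kk$-vector spaces, so it is quasi-isomorphic to its homology $\Tor^R(L,\kk)$ with zero differential. All these maps are $Q$-linear, and $F\otimes_Q-$ preserves quasi-isomorphisms.
\end{proof}

\subsection{Big Cohen--Macaulay modules}
A module $M$ over a noetherian local ring $(D,\mf_D)$, not necessarily finitely generated, is a \emph{balanced big Cohen--Macaulay module} if $M\neq\mf_D M$ and every system of parameters of $D$ is a regular sequence on $M$. We use the following existence theorem.

\begin{theorem}[\cite{Hoc,HH95,And}]\label{thm:bcm}
Every noetherian local ring has a balanced big Cohen--Macaulay module, and this module can be chosen to be a commutative algebra.
\end{theorem}

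For Theorem~\ref{thm:main} we need only modules, and only over rings containing a field. This case is due to Hochster; see also \cite[Sections 8.4 and 8.5]{BH}. The next lemma is standard, but we include a proof.

\begin{lemma}\label{lem:flat}
Let $\pf\subset S$ be a prime ideal of height $c$, and let $M$ be a balanced big Cohen--Macaulay module over $S/\pf$. Then $\Tor^S_i(N,M)=0$ for all $i>c$ and all $S$-modules $N$.
\end{lemma}
\begin{proof}
This holds for $i>\dim S$, and we use descending induction on $i$. So let $i>c$ and assume that $\Tor^S_{i+1}(-,M)=0$. Then $\Tor^S_i(-,M)$ preserves injections. By passing to direct limits and prime filtrations, we may assume that $N=S/\qf$ for a prime $\qf$.

If there is an element $s\in\pf\setminus\qf$, then multiplication by $s$ on $\Tor^S_i(S/\qf,M)$ is injective. It is also zero, because $sM=0$. Hence this module vanishes.

Otherwise $\pf\subseteq\qf$. Let $d:=\hgt\qf$, and choose a regular sequence $y_1,\dots,y_d$ in $\qf$ whose first $c$ elements lie in $\pf$. Then $S/\qf$ embeds into $S/(y_1,\dots,y_d)$. Thus $\Tor_i^S(S/\qf,M)$ embeds into the Koszul homology $H_i(y_1,\dots,y_d;M)$. We have
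\[
\dim S/(\pf,y_{c+1},\dots,y_d)\leq\dim S-d=\dim S/\pf-(d-c).
\]
So $y_{c+1},\dots,y_d$ is part of a system of parameters of $S/\pf$, and it is therefore $M$-regular. As $y_1,\dots,y_c$ annihilate $M$, we get
\[
H_i(y_1,\dots,y_d;M)\cong{\textstyle\bigwedge^i}(S^c)\otimes_SM/(y_{c+1},\dots,y_d)M=0.\qedhere
\]
\end{proof}

\section{A vanishing theorem for maps of Tor}\label{sec:tor}
The following theorem is the key step.

\begin{theorem}\label{thm:tor}
Let $S$ be a regular local ring with residue field $\kk$, and let $R=S/\af$ with $\hgt\af=c$. Let
\[
N_0\xrightarrow{f_1}N_1\xrightarrow{f_2}\cdots\xrightarrow{f_{c+1}}N_{c+1}
\]
be maps of complexes of $R$-modules such that $\Tor^R(f_i,\kk)=0$ for all $i$. Then $\Tor^S(f_{c+1}\circ\dots\circ f_1,\kk)=0$.
\end{theorem}
\begin{proof}
Choose a prime $\pf\supseteq\af$ of height $c$ and a balanced big Cohen--Macaulay module $M$ over $S/\pf$. Then $M$ is an $R$-module, and by Lemma~\ref{lem:flat} we have
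\begin{equation}\label{eq:M}
M/\mf M\neq0\qquad\text{and}\qquad\Tor^S_q(R,M)=0\quad\text{for }q>c.
\end{equation}
These are the only properties of $M$ that we use.

Let $A$ be as in Subsection~\ref{ssec:dga}. Choose semi-free resolutions $P_i\to N_i$ over $A$, together with lifts $P_{i-1}\to P_i$ of the maps $f_i$. Let $Z$ be a free resolution of $\kk$ over $R$. For a DG module $X$ over $A\otimes_SR$ we set
\[
\Phi_i(X):=H(P_i\otimes_AX\otimes_RZ).
\]
Each $\Phi_i$ takes quasi-isomorphisms to isomorphisms, and short exact sequences to long exact sequences. The lift of $f_i$ induces a natural transformation $\varphi_i\colon\Phi_{i-1}\to\Phi_i$. We evaluate these on two kinds of DG modules.

First, let $Y:=A\otimes_SM$, where $A$ acts on the left factor and $R$ acts on the right factor. Then $P_i\otimes_AY\otimes_RZ=P_i\otimes_S(M\otimes_RZ)$. Lemma~\ref{lem:split} with $Q=S$ gives
\begin{equation}\label{eq:total}
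\Phi_i(Y)\cong\Tor^S(N_i,\kk)\otimes_\kk\Tor^R(M,\kk),
\end{equation}
and under this isomorphism $\varphi_i$ becomes $\Tor^S(f_i,\kk)\otimes\mathrm{id}$.

Second, let $L$ be an $R$-module, regarded as a DG module through the map $A\otimes_SR\to H_0(A\otimes_SR)=R$. Then
\[
P_i\otimes_AL\otimes_RZ=(P_i\otimes_AR)\otimes_R(L\otimes_RZ).
\]
Lemma~\ref{lem:split} with $Q=R$ gives $\Phi_i(L)\cong\Tor^R(N_i,\kk)\otimes_\kk\Tor^R(L,\kk)$, and $\varphi_i$ becomes $\Tor^R(f_i,\kk)\otimes\mathrm{id}$. By our hypothesis,
\begin{equation}\label{eq:layer}
\varphi_i\colon\Phi_{i-1}(L)\to\Phi_i(L)\quad\text{is zero.}
\end{equation}

Now we build $Y$ from $c+1$ modules of the second kind. For $q\geq0$, let $Y^{(q)}\subseteq Y$ consist of the cycles of degree $q$ and of all elements of higher degree. This is a DG submodule, because $A\otimes_SR$ is concentrated in non-negative degrees. We have $Y^{(0)}=Y$, and $Y^{(c+1)}$ is acyclic by \eqref{eq:M}. The projection
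\[
Y^{(q)}/Y^{(q+1)}\longrightarrow H_q(Y)=\Tor^S_q(R,M)
\]
is a quasi-isomorphism of DG modules, where the target is placed in degree $q$ and $A\otimes_SR$ acts on it through $H_0(A\otimes_SR)=R$. So \eqref{eq:layer} shows that $\varphi_i$ is zero on $\Phi_{i-1}(Y^{(q)}/Y^{(q+1)})$.

Let $F_i^q$ be the image of $\Phi_i(Y^{(q)})$ in $\Phi_i(Y)$. If $u\in\Phi_{i-1}(Y^{(q)})$, then $\varphi_i(u)$ maps to zero in $\Phi_i(Y^{(q)}/Y^{(q+1)})$. Hence $\varphi_i(u)$ comes from $\Phi_i(Y^{(q+1)})$. This proves that $\varphi_i(F_{i-1}^q)\subseteq F_i^{q+1}$. Since $F_0^0=\Phi_0(Y)$ and $F_{c+1}^{c+1}=0$, the composite $\varphi_{c+1}\circ\dots\circ\varphi_1$ is zero on $\Phi_0(Y)$.

By \eqref{eq:total}, this composite is the tensor product over $\kk$ of the map $\Tor^S(f_{c+1}\circ\dots\circ f_1,\kk)$ with the identity of $\Tor^R(M,\kk)$. The latter space is nonzero, because it contains $M/\mf M$. The claim follows.
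\end{proof}

\section{A bound for the regularity}\label{sec:reg}
In this section, $S=\kk[x_1,\dots,x_n]$ is standard graded, $\af\subsetneq S$ is homogeneous of height $c$, and $\mf$ is the graded maximal ideal of $R=S/\af$. The short exact sequence $0\to\mf\to R\to\kk\to0$ gives $P^R_\mf=(P^R_\kk-1)/t$. So the following theorem is inequality \eqref{eq:serre}.

\begin{theorem}\label{thm:serre}
There is a coefficientwise inequality
\[
P^S_R(t,z)\leq(1+tz)^n\sum_{r=0}^cP^R_\mf(t,z)^r .
\]
\end{theorem}
\begin{proof}
Let $G$ be the minimal graded free resolution of $\mf$ over $R$. Put $G^0:=R$ and $G^{r+1}:=G\otimes_RG^r$. The map $G\to\mf\subset R$ induces maps $G^{r+1}\to G^r$ with image in $\mf G^r$. These are maps between complexes of free $R$-modules, so they induce zero on $\Tor^R(-,\kk)$.

Let $T_r$ be the image of $\Tor^S(G^r,\kk)$ in $\Tor^S(G^0,\kk)=\Tor^S(R,\kk)$. The $T_r$ form a descending chain of bigraded subspaces, and Theorem~\ref{thm:tor} shows that $T_{c+1}=0$.

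It remains to estimate $T_r/T_{r+1}$. The map $G^{r+1}\to\mf\otimes_RG^r=\mf G^r$ is a quasi-isomorphism. Hence we have an exact sequence
\[
\Tor^S(G^{r+1},\kk)\longrightarrow\Tor^S(G^r,\kk)\longrightarrow\Tor^S(G^r/\mf G^r,\kk),
\]
and $T_r/T_{r+1}$ is a subquotient of its last term. Since $G$ is minimal, $G^r/\mf G^r$ is the vector space $\Tor^R(\mf,\kk)^{\otimes r}$ with zero differential. Thus the last term is $\Tor^R(\mf,\kk)^{\otimes r}\otimes_\kk\Tor^S(\kk,\kk)$, whose generating series is $P^R_\mf(t,z)^r(1+tz)^n$. Summing over $0\leq r\leq c$ yields the claim.
\end{proof}

\begin{corollary}\label{cor:rate}
Let $i\geq0$, and let $\rho\geq1$ be a real number such that
\[
\Tor^R_{a+1}(\kk,\kk)_j=0\qquad\text{for }0\leq a\leq i\text{ and }j>\rho a+1.
\]
Then $\Tor^S_i(R,\kk)_j=0$ for $j>\rho i+c$.
\end{corollary}
\begin{proof}
Suppose that $\Tor^S_i(R,\kk)_j\neq0$. By Theorem~\ref{thm:serre}, we can write
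\[
t^iz^j=(tz)^b\prod_{l=1}^rt^{a_l}z^{j_l}
\]
with $r\leq c$ and $b\geq0$, where each $t^{a_l}z^{j_l}$ occurs in $P^R_\mf$. Here $a_l\leq i$, so $j_l\leq\rho a_l+1$. Hence $j\leq b+\rho(i-b)+r\leq\rho i+c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $R$ is Koszul, then Corollary~\ref{cor:rate} applies to every $i$ with $\rho=1$. So $\Tor_i^S(R,\kk)_j=0$ whenever $j-i>c$.
\end{proof}

The proof shows a little more: it is enough that the resolution of $\kk$ over $R$ is linear up to homological degree $\pdim R+1$.

\begin{corollary}\label{cor:EG}
Let $\kk$ be algebraically closed, and let $X\subseteq\mathbb P^{n-1}$ be an irreducible non-degenerate variety of codimension $c$ and degree $e$. Assume that its homogeneous coordinate ring $R$ is Koszul. Then:
\begin{enumerate}
\item $H^i(\mathbb P^{n-1},\mathcal I_X(j))=0$ for all $i\geq1$ and $j\geq c+1-i$.
\item $\reg R\leq e-1$.
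\item If $e\geq2c$, then $\reg R\leq e-c$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, the ideal of $X$ is $(c+1)$-regular, and this implies (1). Part (2) follows from the classical inequality $e\geq c+1$. For (3), note that $\reg R\leq c\leq e-c$.
\end{proof}

\section{Products and Massey products}\label{sec:massey}
We return to the local setting. By \eqref{eq:zigzag}, products and Massey products of classes in $H_{\geq1}(K_R)$ can be computed in the non-unital DGA $A_{\geq1}\otimes_S\kk$. A ring is Golod when this DGA is as trivial as possible. The next theorem limits how far from trivial it can be. In the language of \cite{FH}, it is a bound of Lusternik--Schnirelmann type.

\begin{theorem}\label{thm:model}
There is a field extension $\kk\subseteq\kk'$ such that $A_{\geq1}\otimes_S\kk'$ is connected by quasi-isomorphisms of non-unital graded-commutative DGAs to a DGA $C$ with $C^{c+1}=0$.
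\end{theorem}
\begin{proof}
Let $\pf\supseteq\af$ be a prime of height $c$, and let $B$ be a balanced big Cohen--Macaulay algebra over $S/\pf$. Since $\nf B\neq B$, there is a surjection from $B$ onto a field $\kk'$ containing $\kk$. Let $W\to\kk'$ be a Tate resolution over $B$. We only need that $W$ is a graded-commutative DGA which is a free resolution of $\kk'$ over $B$.

The differential maps $A_1$ into $\af$, and $\af B=0$. Therefore $D:=A_{\geq1}\otimes_SB$ is a non-unital DGA of free $B$-modules. Its homology is $\Tor^S_{\geq1}(R,B)$, which vanishes in degrees above $c$ by Lemma~\ref{lem:flat}. So the DG ideal $D_{>c}+\partial D_{c+1}$ is acyclic. Let $D'$ be the quotient of $D$ by this ideal. It is concentrated in degrees $1,\dots,c$, and hence $(D')^{c+1}=0$.

Set $C:=D'\otimes_BW$. Then $C^{c+1}=0$, and we have maps of DGAs
\[
A_{\geq1}\otimes_S\kk'=D\otimes_B\kk'\longleftarrow D\otimes_BW\longrightarrow D'\otimes_BW=C .
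\]
The left one is a quasi-isomorphism because $D$ is a complex of free $B$-modules. The right one is a quasi-isomorphism because $W$ is such a complex.
\end{proof}

\begin{corollary}\label{cor:massey}
Let each of $\alpha_1,\dots,\alpha_a$ be an element of a Massey product, of any arity at least two, of classes in $H_{\geq1}(K_R)$. Let $\beta_1,\dots,\beta_b\in H_{\geq1}(K_R)$. If $2a+b>c$, then
\[
\alpha_1\cdots\alpha_a\,\beta_1\cdots\beta_b=0 .
\]
In particular, $H_{\geq1}(K_R)^{c+1}=0$.
\end{corollary}
\begin{proof}
Extension of scalars to $\kk'$ is injective on homology. Maps of DGAs take Massey products into Massey products, and quasi-isomorphisms identify them; see \cite[Theorem 1.5]{May} and \cite[Proposition 2.2]{Kat}. So we may compute in $C$. By the definition of a Massey product, each $\alpha_i$ is represented by a cycle in $C^2$. Hence the whole product is represented by a cycle in $C^{2a+b}=0$.
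\end{proof}

For $c=1$, the corollary says that all Massey products are zero. If $\af\subseteq\nf^2$, this is the theorem of Shamash \cite{Sha} that quotients by ideals of height one are Golod.

\section{Two cases where the nilpotency is visible}\label{sec:direct}
In this section $S$ is again a standard graded polynomial ring. In the following two situations, the existence of big Cohen--Macaulay modules is not needed.

If $\af$ is a monomial ideal, then it lies in an ideal $\pf$ generated by $c$ variables. In the proofs of Theorems~\ref{thm:tor} and \ref{thm:model} we can take $M=B=S/\pf$. The role of the general $M$ is to act as a substitute for this coordinate subspace.

For reduced rings in characteristic zero, there is an explicit nilpotent subalgebra of $K_R$. It uses Herzog's description of Koszul cycles by Jacobians \cite{Her}, which was applied to Golod rings in \cite{HH13}.

\begin{proposition}
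Assume that $\kk$ has characteristic zero, that $\af$ is radical, and that all its minimal primes have height $c$. Then $K_R$ has a DG ideal $\df$ with $\df^{c+1}=0$ such that $\kk\oplus\df\to K_R$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
Identify $K_R$ with $\Omega_S^\bullet\otimes_SR$, so that its differential $\partial$ is contraction with the Euler vector field. Let $\df$ be the ideal generated by the forms $df$, for $f\in\af$ homogeneous. It is a DG ideal, because $\partial(df)=(\deg f)f$ is zero in $R$.

The quotient $K_R/\df$ is $\Omega_R^\bullet$. It carries the exterior derivative $d$, and $\partial d+d\partial$ is multiplication by the internal degree. So the homology of $K_R/\df$ is $\kk$, which gives the quasi-isomorphism.

At each minimal prime, the Jacobian matrix of $\af$ has rank at most $c$. Since $R$ is reduced, its minors of size $c+1$ vanish in $R$. This means that $\df^{c+1}=0$.
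\end{proof}

\section{Remarks and Questions}\label{sec:remarks}

\subsection{Sharpness}
For $c,m\geq1$, consider the ideal
\[
\af=(x_iy_{ij}\colon 1\leq i\leq c,\ 1\leq j\leq m).
\]
It has height $c$, and its quotient $R$ is Koszul because $\af$ is generated by quadratic monomials. The ring $R$ is a tensor product of $c$ rings of regularity $1$ and projective dimension $m$. Thus $\reg R=c$ and $\pdim R=cm$. So Theorem~\ref{thm:main} is sharp for every codimension, also when the projective dimension is arbitrarily large.

By the K\"unneth formula, $H_{\geq1}(K_R)^c\neq0$ in this example, so the exponent in Theorem~\ref{thm:model} cannot be lowered. The number of maps in Theorem~\ref{thm:tor} cannot be lowered either, since this would improve Theorem~\ref{thm:main}. Finally, a complete intersection of $c$ forms of degree $d\geq2$ attains the bound of Corollary~\ref{cor:rate} for $i=c$ and $\rho=d-1$.

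\subsection{The projective dimension}
For an arbitrary ideal generated by $g$ quadrics, the bound on the projective dimension given by Ananyan and Hochster \cite{AH} is exponential in $g$. For Koszul algebras there is a quadratic bound, for which we know no reference. Its proof is independent of the rest of this paper.

\begin{proposition}\label{prop:pdim}
If $R=S/\af$ is Koszul and $\af$ is minimally generated by $g$ quadrics, then $\pdim R\leq g^2$.
\end{proposition}
\begin{proof}
By \cite{ACI}, $\Tor_2^S(R,\kk)$ is concentrated in degrees $3$ and $4$, and its part of degree $4$ is spanned by products. In other words, the syzygies of $\af$ are generated by linear syzygies and Koszul relations.

Write a linear syzygy as $\sigma=\sum_{r=1}^p\ell_r\otimes q_r\in S_1\otimes_\kk\af_2$, where the $\ell_r$ are linearly independent and so are the $q_r$. Let $U_\sigma$ be the span of the $q_r$. Let $U$ be the sum of all the $U_\sigma$, and let $D:=\dim_\kk U$. Choose a basis $f_1,\dots,f_g$ of $\af_2$ that starts with a basis of $U$.

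We first show that $f_{D+1},\dots,f_g$ is a regular sequence on $S/(U)$. Let $E_j$ be the Koszul homology $H_1(f_1,\dots,f_j;S)$. There are exact sequences
\[
0\longrightarrow E_{j-1}/f_jE_{j-1}\longrightarrow E_j\longrightarrow\bigl(0:_{S/(f_1,\dots,f_{j-1})}f_j\bigr)\longrightarrow0 .
\]
Suppose that $j>D$ and that $E_D\to E_j$ is surjective, as is the case for $j=g$. Then the last term vanishes, and $E_D\to E_{j-1}$ is surjective by Nakayama's lemma. Descending induction on $j$ proves the claim. Hence
\[
\pdim R=\pdim S/(U)+g-D .
\]

Next, we show that the elements of $U$ can be written in $D^2$ linear forms. Choose linear syzygies $\sigma_1,\dots,\sigma_m$ such that the numbers $D_a:=\dim_\kk(U_{\sigma_1}+\dots+U_{\sigma_a})$ satisfy $0=D_0<D_1<\dots<D_m=D$. Fix $a$, put $d:=D_a-D_{a-1}$, and write $\sigma_a=\sum_{r=1}^p\ell_r\otimes q_r$ as above. Then $p\leq D_a$, and we may assume that $q_1,\dots,q_{p-d}$ lie in $U_{\sigma_1}+\dots+U_{\sigma_{a-1}}$.

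Since the $\ell_r$ form a regular sequence, $q_r=\sum_sb_{rs}\ell_s$ for an alternating matrix $(b_{rs})$ of linear forms. Up to sign, its last $d$ rows contain at most
\[
(p-1)+\dots+(p-d)\leq\binom{D_a}2-\binom{D_{a-1}}2
\]
different entries off the diagonal. Together with the $\ell_r$, these suffice to express $q_{p-d+1},\dots,q_p$. Summing over $a$, we need at most
\[
\binom D2+\sum_{a=1}^mD_a\leq\binom D2+\binom{D+1}2=D^2
\]
linear forms. Hilbert's syzygy theorem gives $\pdim S/(U)\leq D^2$, and therefore $\pdim R\leq D^2+g-D\leq g^2$.
\end{proof}

\subsection{Open questions}
Two natural strengthenings remain open to us. The first is the bound $\pdim R\leq g$, which is part of the question of Avramov, Conca and Iyengar. By Theorem~\ref{thm:main}, it would follow from a positive answer to the next question.

\begin{question}
Let $R$ be a Koszul algebra of codimension $c$ defined by $g$ quadrics. Is $\Tor_i^S(R,\kk)_j=0$ whenever $2i-j>g-c$?
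\end{question}

The second concerns the range of small degrees that is left out in Corollary~\ref{cor:EG}.

\begin{question}
Does the inequality $\reg R\leq e-c$ hold for Koszul domains with $e<2c$?
\end{question}

\end{document}
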